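\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\U{\mathcal{U}}
\def\C{\mathcal{C}}
\def\D{\mathbf{D}}
\def\eps{\varepsilon}
\def\spec{\operatorname{spec}}
\newcommand{\av}[1]{\langle #1\rangle_Q}

\title[Geometric control from measurable sets]{An uncertainty principle for measurable sets satisfying the Geometric Control Condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a function with spectrum in an annulus of radius $R$ and fixed width is controlled in $L^2$ by its restriction to any measurable set satisfying the Geometric Control Condition, with constant $O(R^\eps)$ for every $\eps>0$. This answers a question of Green, Jaye and Mitkovski in every dimension, up to the factor $R^\eps$. The result extends to positively curved convex hypersurfaces and fails for general smooth submanifolds. As an application, waves whose damping is bounded, measurable and geometrically controlling decay faster than any power of time.
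\end{abstract}

\maketitle

\section{Introduction}

This paper concerns how much of a function with spectrum near a large sphere can be seen from a rough set. Such estimates govern the stabilization of waves, where rough sets correspond to discontinuous damping.

Let $d\ge2$. A measurable set $E\subset\R^d$ satisfies the $k$-dimensional \emph{geometric control condition} ($k$-GCC), with parameters $\ell,\gamma>0$, if it occupies at least the proportion $\gamma$ of every $k$-dimensional cube of side $\ell$. The $1$-GCC implies all the others. We write $\spec f$ for the support of $\widehat f$, $\U_\delta(S)$ for the $\delta$-neighborhood of $S$, and $\|f\|$ for the $L^2$ norm over the whole space.

The Paneah--Logvinenko--Sereda (PLS) theorem, in Kovrijkine's form \cite{K}, states that $\|f\|\le Ce^{CR}\|f\|_{L^2(E)}$ if $E$ satisfies the $d$-GCC and $\spec f\subset B(0,R)$. Green, Jaye and Mitkovski \cite{GJM} proved that $\|f\|\le C_\delta\|f\|_{L^2(\U_\delta(E))}$, uniformly in $R$, if $E$ satisfies the $1$-GCC and $\spec f$ lies in an annulus of radius $R$ and fixed width. They asked whether $\U_\delta(E)$ can be replaced by $E$.

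Positive answers are known under additional structure. Jaye and Sethi treated the radial case \cite{JS1}, which was found independently by Wei, Duan and Xu (see \cite{JS2}). They also treated $\mathbb T^2$ with a weight in $H^{1/2}\cap L^\infty$, with less regularity for shrinking annuli \cite{JS2}. Green and Kleinhenz \cite{GK} studied shrinking annuli and uniformly continuous weights in $\R^d$. For a general $1$-GCC set, we know of no earlier bound better than $e^{CR}$.

\begin{thm}\label{sphere}
Let $E$ satisfy the $1$-GCC and let $\beta,\eps>0$. There is $C=C(d,\ell,\gamma,\beta,\eps)$ such that
\[ \|f\|\le C(1+R)^\eps\|f\|_{L^2(E)} \]
whenever $R\ge0$ and $f\in L^2(\R^d)$ has spectrum in $\{\xi:||\xi|-R|\le\beta\}$.
\end{thm}

This is a special case of our main result, which also quantifies the effect of passing to a neighborhood.

\begin{thm}\label{convex}
Let $\Sigma\subset\R^d$ be the smooth boundary of a compact convex body, with positive Gaussian curvature. Let $E$ satisfy the $1$-GCC and let $\beta,\eps>0$. There is $C=C(\Sigma,\ell,\gamma,\beta,\eps)$ such that, if $R\ge1$ and $f\in L^2(\R^d)$ has spectrum in $\U_\beta(R\Sigma)$, then
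\begin{align}
\|f\|&\le CR^\eps\|f\|_{L^2(E)},\label{main1}\\
\|f\|&\le C(1+\delta^{-2}R^{-1})^\eps\|f\|_{L^2(\U_\delta(E))}\qquad(0<\delta\le1).\label{main2}
\end{align}
\end{thm}

Since $\min\{R,\delta^{-2}R^{-1}\}\le\delta^{-1}$, the constant for $\U_\delta(E)$ is $O(\delta^{-\eps})$ uniformly in $R$. It is bounded once $\delta\ge R^{-1/2}$. The proof in \cite{GJM} gives a fixed power of $1/\delta$, and that only for $R$ larger than another such power.

The neighborhood estimate of \cite{GJM} holds for $k$-GCC sets and every compact $C^1$ submanifold of codimension $k$, and it was asked there whether neighborhoods are needed in this generality. They are, even if a polynomial loss is allowed.

\begin{thm}\label{counter}
Let $1\le k\le d-1$. There are a compact $C^\infty$ submanifold $\Sigma$ of codimension $k$, a set $E$ satisfying the $1$-GCC, and, for all large $j$, nonzero $f_j\in L^2(\R^d)$ such that, with $R_j=2^j$,
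\[ \spec f_j\subset\U_1(R_j\Sigma),\qquad \|f_j\|_{L^2(E)}\le R_j^{-j/2}\|f_j\|. \]
\end{thm}

We have not been able to decide whether Theorem \ref{sphere} holds with $\eps=0$. That endpoint, which is the question exactly as posed in \cite{GJM}, remains open.

\subsection{Application to damped wave equations}

For $s>0$ and $a\ge0$, consider
\begin{equation}\label{wave} u_{tt}+a(x)u_t+(1-\Delta)^{s/2}u=0\qquad\text{on }\R^d, \end{equation}
with energy $\mathcal E(t)=\|(u(t),u_t(t))\|_{H^{s/2}\times L^2}$.

\begin{thm}\label{decay}
Let $a\ge0$ be a bounded Borel function whose integrals over all segments of some fixed length are bounded below by a positive constant. For every $\nu>\max\{4/s-2,0\}$ there is $C$ such that
\[ \mathcal E(t)\le C(1+t)^{-1/\nu}\|(u(0),u_t(0))\|_{H^s\times H^{s/2}}\qquad(t\ge0). \]
In particular, for $s\ge2$ the decay is faster than any power of $t$.
\end{thm}

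For uniformly continuous $a$, Burq and Joly \cite{BJ} proved exponential decay when $s=2$. Under the same hypothesis, \cite{GJM} gives exponential decay for $s\ge2$ and the endpoint $\nu=4/s-2$ for $s<2$. Without regularity or periodicity, the best earlier rate we know for $s\ge2$ is logarithmic \cite{IS}. Whether exponential decay persists for discontinuous $a$, as asked in \cite{BJ}, remains open.

\section{A weighted inequality for spectra in convex regions}

The main ingredient is a lower bound for a weighted $L^2$ norm in terms of geometric means of the weight along tubes. It is a reverse counterpart of Stein's conjectured weighted extension inequality, which is now known to fail by a power \cite{CFKOZZ}.

Write $z=(t,x)\in\R\times\R^n$, and let $(\tau,\xi)$ be the frequency of the plane wave $e^{i(t\tau-x\cdot\xi)}$. Let $\Psi_n(\Lambda,V)$ consist of the functions $\psi\in C^3(\R^n)$ with
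\[ \Lambda^{-1}I\le D^2\psi\le\Lambda I,\qquad |D^3\psi|\le\Lambda/V. \]
For $v\in\R^n$ put $p_v(\tau,\xi)=\tau-v\cdot\xi+\psi(v)$. Let $\C(\psi)$ be the space of $f\in L^2(\R^{1+n})$ such that every $p_v$ is nonnegative on $\spec f$. For such $f$ and $\rho>0$, define $f_{\rho,v}\in\C(\psi)$ by applying the Fourier multiplier $e^{-p_v/\rho^2}$.

Taking $b=\Lambda^{-1}(\xi-\nabla\psi(v))$ in the inequality $p_{v+b}\ge0$ gives
\begin{equation}\label{gauss} p_v\ge|\xi-\nabla\psi(v)|^2/(2\Lambda)\quad\text{on }\spec f. \end{equation}
Since $\nabla\psi$ is bi-Lipschitz, Plancherel's theorem yields
\begin{equation}\label{bessel} \rho^{-n}\int\|f_{\rho,v}\|^2\,dv\lesssim\|f\|^2. \end{equation}

Let $a_0,\dots,a_n\in\R^n$ be the vertices of a regular simplex inscribed in the unit sphere, with $a_0=0$ if $n=0$. With independent standard Cauchy variables $Z_0,\dots,Z_n$, set
\[ (T,X)=\frac1{n+1}\sum_{i=0}^nZ_i\,(1,a_i). \]
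In suitable linear coordinates, the density $\Phi$ of $(T,X)$ is a product of Cauchy densities. Hence
\begin{equation}\label{Phi} |\nabla\Phi|\lesssim\Phi,\qquad \mathbb P(|(T,X)|>\lambda)\lesssim\lambda^{-1},\qquad |\widehat\Phi(\zeta)|\le e^{-c|\zeta|}. \end{equation}
Our tube averages are
\[ K_{\rho,v}w(z)=\mathbb E\,w\bigl(z+\rho^{-2}T(1,v)+\rho^{-1}(0,X)\bigr). \]

\begin{thm}\label{key}
Let $n\ge0$, $\alpha>0$ and $A,\Lambda\ge1$. There is $C$ such that, for all $V\ge2$, $\psi\in\Psi_n(\Lambda,V)$, $f\in\C(\psi)$ and measurable $0\le w\le A\log V$,
\begin{equation}\label{keyineq}
\int_{|v|\le V}\int e^{K_{1,v}w}|f_{1,v}|^2\,dz\,dv\le CV^\alpha\int e^w|f|^2\,dz.
\end{equation}
\end{thm}

Let $\D_n(\alpha)$ denote this assertion for given $n,\alpha$ and all $A,\Lambda$. The substitution $(t,x)\mapsto(\rho^{-2}t,\rho^{-2}tv_0+\rho^{-1}x)$ replaces $\psi$ by $\rho^{-2}\psi(v_0+\rho\,\cdot)$, and the indices $(\rho,v_0+\rho b)$ by $(1,b)$. So $\D_n(\alpha)$ implies
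\begin{equation}\label{scaled}
\rho^{-n}\int_{|v-v_0|\le U\rho}\int e^{K_{\rho,v}w}|f_{\rho,v}|^2\,dz\,dv\lesssim U^\alpha\int e^w|f|^2
\end{equation}
whenever $\psi\in\Psi_n(\Lambda,V)$, $U\ge2$, $U\rho\lesssim V$ and $0\le w\lesssim\log U$.

We prove Theorem \ref{key} by repeatedly lowering $\alpha$. Jensen's inequality controls each velocity $v$ separately. For all but a few velocities, the averaged weight is nearly constant in some spatial direction, and this reduces a range of scales to a problem in one dimension less. The use of Jensen's inequality is classical in this subject \cite{HJ}. The induction on scale and dimension follows the pattern of Bourgain--Guth \cite{BG} and Bourgain--Demeter \cite{BD}, and Lemma \ref{det} is related to velocity averaging \cite{GLPS}. No restriction or decoupling theorem is used.

\begin{lem}\label{jensen}
For $f\in\C(\psi)$, bounded real $w$, and all $\rho,v$,
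\[ \int e^{K_{\rho,v}w}|f_{\rho,v}|^2\le e^{\Lambda}\int e^w|f|^2. \]
In particular, $\D_n(n)$ holds, and $\D_0(\alpha)$ holds for every $\alpha>0$.
\end{lem}

\begin{proof}
Fix $s>0$ and put $P_vw(z)=\mathbb E\,w(z+sZ_0(1,v))$. For almost every $z$, the function $F(y)=e^{iy\psi(v)}f(z+y(1,v))$ belongs to the Hardy space $H^2$ of the upper half-plane, and $F(is)=(e^{-sp_v}f)(z)$. Since $\log|F|$ is at most its Poisson integral,
\[ e^{P_vw}|e^{-sp_v}f|^2\le\exp\bigl(P_v(w+\log|f|^2)\bigr)\le P_v(e^w|f|^2). \]
Integrate in $z$, and apply the result successively with the velocities $v+\rho a_i$ and $s=\rho^{-2}/(n+1)$. The averages compose to $K_{\rho,v}$. Since $\sum a_i=0$, the multipliers compose to $e^{-\theta}e^{-p_v/\rho^2}$ with a constant $0\le\theta\le\Lambda/2$.
\end{proof}

\begin{prop}\label{improve}
Let $n\ge1$ and $0<\alpha\le n$. If $\D_n(\alpha)$ and $\D_{n-1}(\alpha/4)$ hold, then so does $\D_n(\alpha-\alpha^2/(100n))$.
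\end{prop}

Starting from $\alpha=n$, the iterates of $\alpha\mapsto\alpha-\alpha^2/(100n)$ tend to zero. Thus Theorem \ref{key} follows by induction on $n$. The rest of this section proves the proposition.

Fix $\psi,f,w$ as in Theorem \ref{key}. Constants may depend on $n,\alpha,A,\Lambda$, and by Lemma \ref{jensen} we may take $V$ large. Set
\[ \rho=V^{4/5},\qquad L=V^{\alpha/(50n)}\le V^{1/50},\qquad r=\rho/L\ge V^{3/4}, \]
and write $w_u=K_{\rho,u}w$. Tile $\R^{1+n}$ by \emph{cells} $Q$, which are boxes of side $V^{-5/4}$ in $t$ and $V^{-1/4}$ in each $x_i$. Let $\av F$ be the mean of $F$ over $Q$.

A \emph{short average} is an operator $KF=\mathbb EF(\cdot+Y)$ with
\[ Y=\mu^{-2}T'(1,v)+\mu^{-1}(0,X'),\qquad \mu\ge r,\quad |v|\le4V, \]
where $\mathbb P(|(T',X')|>\lambda)\lesssim\lambda^{-1}$. Measured in units of the sides of a cell, $Y$ has size $O(V^{-1/4}|(T',X')|)$. Therefore
\begin{equation}\label{short} |\av{KF}-\av F|\lesssim V^{-1/8}\|F\|_\infty. \end{equation}

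\begin{lem}\label{det}
There is a set $\mathcal N\subset\R^n$ of $O(L^{3n})$ unit vectors with the following property. For each cell $Q$, all $|u|\le3V$ outside a set of measure $O(\rho^nL^{7n})$ admit $e\in\mathcal N$ with
\begin{equation}\label{flat} \av{|e\cdot\nabla_xw_u|}\lesssim\rho L^{-3}\log V. \end{equation}
\end{lem}

\begin{proof}
Put $\tilde w=w\mathbf 1_{3Q}$, and consider the positive semidefinite matrix
\[ M_u=\rho^{-2}|Q|^{-1}\int_{\R^{1+n}}\nabla_xK_{\rho,u}\tilde w\otimes\nabla_xK_{\rho,u}\tilde w. \]
Use the frequency variables $(\omega,h)=(\tau/\rho^2,\xi/\rho)$. By Plancherel's theorem and \eqref{Phi},
\[ M_u\le\int h\otimes h\;e^{-c|h|-c|\omega-u\cdot h/\rho|}\,d\mu(\omega,h), \]
where the positive measure $\mu$ is independent of $u$ and has mass $|Q|^{-1}\|\tilde w\|^2\lesssim(\log V)^2$. The Cauchy--Binet formula gives
\[ \det M_u\le\frac1{n!}\int\det(h_1,\dots,h_n)^2\prod_{i=1}^ne^{-c|h_i|-c|\omega_i-u\cdot h_i/\rho|}\,d\mu^{\otimes n}. \]
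For independent $h_i$, the integral of $\prod_ie^{-c|\omega_i-u\cdot h_i/\rho|}$ in $u$ is $C\rho^n/|\det(h_1,\dots,h_n)|$. Hence
\[ \int\det M_u\,du\lesssim\rho^n(\log V)^{2n}. \]
So, outside a set of measure $O(\rho^nL^{7n})$, the least eigenvalue of $M_u$ is at most $L^{-6}$. A corresponding unit eigenvector $e_0$ satisfies $\av{|e_0\cdot\nabla_xK_{\rho,u}\tilde w|}\le\rho L^{-3}$.

By \eqref{Phi}, $|\nabla_xK_{\rho,u}F|\lesssim\rho K_{\rho,u}|F|$. On $Q$ this gives
\[ |\nabla_xK_{\rho,u}(w-\tilde w)|\lesssim\rho V^{-1/4}\log V,\qquad |\nabla_xw_u|\lesssim\rho\log V. \]
Let $\mathcal N$ be an $L^{-3}$-net of the unit sphere, and take $e\in\mathcal N$ nearest to $e_0$.
\end{proof}

The next lemma exploits a direction in which a weight varies slowly.

\begin{lem}\label{slice}
Fix $|u|\le3V$ and a unit vector $e\in\R^n$. Suppose that
\[ 0\le F_*(z)\le F(z+(0,ye))\lesssim\log V\qquad\text{for all $z$ and }|y|\le L/r. \]
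There are short averages $K'_v$ such that, for every $g\in\C(\psi)$,
\[ r^{-n}\int_{|v-u|\le\rho}\int e^{K'_vF_*}|g_{r,v}|^2\,dz\,dv\lesssim L^{\alpha/2}\int e^F|g|^2. \]
\end{lem}

\begin{proof}
Rescale so that $r=1$ and $u=0$. The velocities then satisfy $|v|\le L$, the hypothesis holds for $|y|\le L$, and $|D^3\psi|\lesssim L^{-2}$. Let $N$ be the unit vector in the direction of $D^2\psi(0)e$, and write $v=v'+bN$ with $v'\perp N$. For $|v'|,|b|\le L$, Taylor's formula gives
\[ e\cdot\nabla\psi(v)=q(b)+O(1), \]
where $q$ is affine with slope comparable to $1$.

Put $\sigma=L^{\alpha/4}$, and fix $\chi\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. Define $g^b$ by applying the multiplier $\chi((e\cdot\xi-q(b))/\sigma)$ to $g$. By \eqref{gauss},
\begin{equation}\label{tail} \|(g-g^b)_{1,v}\|\lesssim e^{-c\sigma^2}\|g\|. \end{equation}

Fix $b$, and use the coordinates $(t,x',y')$ given by $x=x'+(y'+bt)N$, $x'\perp N$. The variables dual to $(t,x')$ are $\tau'=\tau-bN\cdot\xi$ and the projection $\xi'$ of $\xi$ onto $N^\perp$. In these variables,
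\[ p_v=\tau'-v'\cdot\xi'+\psi(v'+bN). \]
Thus, for almost every $y'$, the slice of $g^b$ belongs to $\C(\psi(\cdot+bN))$, and the multiplier $e^{-p_v}$ acts within slices. Let $K'_v$ be the $(n-1)$-dimensional operator $K_{1,v'}$ acting within slices. At the original scale it is a short average. Apply $\D_{n-1}(\alpha/4)$ with $L$ in place of $V$, noting that $\log V\lesssim\log L$, and integrate in $y'$:
\begin{equation}\label{lower}
\int_{|v'|\le L}\int e^{K'_vF_*}|(g^b)_{1,v}|^2\,dz\,dv'\lesssim L^{\alpha/4}\int e^{F_*}|g^b|^2.
\end{equation}

For a fixed Schwartz function $\varkappa$,
\[ g^b(z)=\int\sigma\varkappa(\sigma y)e^{iq(b)y}g(z+(0,ye))\,dy. \]
Plancherel's theorem in $b$ therefore gives
\[ \iint e^{F_*}|g^b|^2\,dz\,db\lesssim\iint\sigma^2|\varkappa(\sigma y)|^2e^{F_*(z)}|g(z+(0,ye))|^2\,dz\,dy. \]
By hypothesis, the range $|y|\le L$ contributes $O(\sigma\int e^F|g|^2)$. The range $|y|>L$ contributes $O(\|g\|^2)$, because $e^{F_*}\le L^{O(1)}$ and $\varkappa$ decays rapidly. For the same reason, replacing $g^b$ by $g$ on the left of \eqref{lower} costs $O(\|g\|^2)$ in total, by \eqref{tail}. Since $F\ge0$, integrating \eqref{lower} over $|b|\le L$ finishes the proof.
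\end{proof}

Now let $\mathcal P=\{(u,v):|u|\le3V,\ |v-u|\le\rho\}$, with the measure $dm=(\rho r)^{-n}du\,dv$, and put $g^{u,v}=(f_{\rho,u})_{r,v}$.

\begin{lem}\label{two}
There are weights $0\le W_{u,v}\lesssim\log V$ such that $\av{W_{u,v}}\ge\av w-O(1)$ for every cell $Q$ and every $(u,v)\in\mathcal P$, and
\begin{equation}\label{twoineq}
\int_{\mathcal P}\int e^{W_{u,v}}|g^{u,v}|^2\,dz\,dm\lesssim V^{\alpha/5}L^{\alpha/2}\int e^w|f|^2.
\end{equation}
\end{lem}

\begin{proof}
Let $\Omega_u$ be the union of the cells for which $u$ is exceptional in Lemma \ref{det}. Assign to each remaining cell the first $e\in\mathcal N$ satisfying \eqref{flat}, and let $\Omega_{u,e}$ be the union of the cells assigned $e$. Put $B=n\log V$.

\emph{Exceptional cells.} Set $W^0_{u,v}=K_{r,v}K_{\rho,u}(w+B\mathbf 1_{\Omega_u})-B$. By \eqref{short}, $\av{W^0_{u,v}}=\av w+O(1)$ for $Q\subset\Omega_u$. Two applications of Lemma \ref{jensen} give
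\[ \int e^{W^0_{u,v}}|g^{u,v}|^2\lesssim\int(\mathbf 1_{\Omega_u}+V^{-n})e^w|f|^2. \]
For each $z$, Lemma \ref{det} shows that
\[ \int_{\mathcal P}(\mathbf 1_{\Omega_u}(z)+V^{-n})\,dm\lesssim L^{8n}\le V^{\alpha/5}. \]
Thus $W^0_{u,v}$ satisfies \eqref{twoineq}.

\emph{The remaining cells.} For $Q\subset\Omega_{u,e}$, consider the points $z$ such that the segment $\{z+(0,ye):|y|\le L/r\}$ lies in $Q$ and $w_u$ oscillates by at most $1$ on it. Let $G_{u,e}$ be the set of these points, over all such $Q$. By \eqref{flat} and Chebyshev's inequality,
\[ \frac{|Q\setminus G_{u,e}|}{|Q|}\lesssim V^{1/4}\frac Lr+\frac Lr\,\rho L^{-3}\log V\lesssim L^{-1}\log V. \]
Apply Lemma \ref{slice} to $g=f_{\rho,u}$ with
\[ F=F_{u,e}=(w_u+B)\mathbf 1_{\Omega_{u,e}},\qquad F_*=(w_u+B-1)\mathbf 1_{G_{u,e}}, \]
and set $W^e_{u,v}=K'_vF_*-B$. The bound on $|Q\setminus G_{u,e}|$ and \eqref{short} give $\av{W^e_{u,v}}\ge\av w-O(1)$ for $Q\subset\Omega_{u,e}$.

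The sets $\Omega_{u,e}$ are disjoint and $\#\mathcal N\lesssim V^n$, so $\sum_ee^{F_{u,e}-B}\lesssim e^{w_u}$. Consequently,
\[ \sum_e\int_{\mathcal P}\int e^{W^e_{u,v}}|g^{u,v}|^2\,dz\,dm\lesssim L^{\alpha/2}\rho^{-n}\int_{|u|\le3V}\int e^{w_u}|f_{\rho,u}|^2\,dz\,du. \]
By \eqref{scaled} with $U=3V^{1/5}$, this is bounded by the right side of \eqref{twoineq}.

Finally, let $W_{u,v}$ equal $\max\{W^0_{u,v},0\}$ on $\Omega_u$ and $\max\{W^e_{u,v},0\}$ on $\Omega_{u,e}$. Taking positive parts adds at most $\int_{\mathcal P}\|g^{u,v}\|^2dm$ to the left side of \eqref{twoineq}. This is $O(\|f\|^2)$ by \eqref{bessel}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{improve}]
Define $\rho_*$ by $\rho^{-2}+r^{-2}+\rho_*^{-2}=1$. For $(u,v)\in\mathcal P$ and $\bar v$ with $|\bar v-v|\le r$ and $|\bar v|\le V$, define $v_*$ by
\[ \bar v=\rho^{-2}u+r^{-2}v+\rho_*^{-2}v_*. \]
Then $\rho_*=1+O(r^{-2})$ and $v_*=\bar v+O(r^{-1})$. Taylor's formula for $\psi$ at $\bar v$ gives
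\[ \rho^{-2}p_u+r^{-2}p_v+\rho_*^{-2}p_{v_*}=p_{\bar v}+\theta \]
with a constant $0\le\theta\lesssim1$. Hence $|f_{1,\bar v}|\lesssim|(g^{u,v})_{\rho_*,v_*}|$.

Next we compare the weights. In the coordinates $(t,x-t\bar v)$, the displacements defining $K_{1,\bar v}$ and $K_{\rho_*,v_*}$ are $(T,X)$ and its image under a linear map $I+O(r^{-1})$. By \eqref{Phi}, their laws differ by $O(r^{-1/2})$ in total variation. Also by \eqref{Phi}, the kernel of $K_{1,\bar v}$ varies by a factor $1+O(V^{-1/4})$ on each cell. The inequality between cell averages in Lemma \ref{two} therefore implies
\[ K_{\rho_*,v_*}W_{u,v}\ge K_{1,\bar v}W_{u,v}-O(1)\ge K_{1,\bar v}w-O(1). \]

Apply \eqref{scaled} to $g^{u,v}$ at scale $\rho_*$, on the ball $|v_*-v|\le2r$. Changing variables from $v_*$ to $\bar v$, we obtain
\[ \int_{\substack{|\bar v-v|\le r\\|\bar v|\le V}}\int e^{K_{1,\bar v}w}|f_{1,\bar v}|^2\,dz\,d\bar v\lesssim r^\alpha\int e^{W_{u,v}}|g^{u,v}|^2. \]
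Integrate with respect to $m$. Each $|\bar v|\le V$ is counted on a set of $m$-measure $\gtrsim1$. So Lemma \ref{two} gives \eqref{keyineq} with constant
\[ Cr^\alpha V^{\alpha/5}L^{\alpha/2}=CV^\alpha L^{-\alpha/2}=CV^{\alpha-\alpha^2/(100n)}.\qedhere \]
\end{proof}

\section{Proof of the main results}

We first derive an estimate that is local in frequency.

\begin{prop}\label{local}
Let $\Sigma,E,\beta$ be as in Theorem \ref{convex}, and let $0<A\le1$. There are $c,\eta,C,R_0>0$, depending only on $\Sigma,\ell,\gamma,\beta,A$, with the following property. If $R\ge R_0$, $2\le V\le\sqrt R$, $\spec f\subset\U_\beta(R\Sigma)$, and $B$ is a ball of radius at most $cV\sqrt R$, then
\[ \|\widehat f\|^2_{L^2(B)}\le CV^A\|f\|^2_{L^2(E)}+CV^{-\eta}\|f\|^2. \]
\end{prop}

\begin{proof}
Let $n=d-1$. The Gauss map of $\Sigma$ is Lipschitz. So, for $c$ small and $R_0$ large, we can choose orthonormal frequency coordinates $(\tau,\xi)$ in which each point of $B\cap\U_\beta(R\Sigma)$ is within $\beta$ of a point of $R\Sigma$ whose outer normal has direction $(-1,v_0)$, with $|v_0|\le V/(2\sqrt R)$. Choose the physical coordinates $(t,x)$ to match the sign convention of Section 2.

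Let $h$ be the support function of the body bounded by $\Sigma$. Fix a smooth convex $\vartheta\ge0$ on $\R^n$ that vanishes for $|v|\le1$ and equals $|v|^2$ plus a constant for large $|v|$. Put $\psi_0(v)=h(-1,v)+\vartheta(v)$. Positive curvature and the homogeneity of $h$ give $\psi_0\in\Psi_n(\Lambda,1)$, with $\Lambda$ independent of the chosen coordinates. For $(\tau,\xi)\in\U_\beta(R\Sigma)$ and all $v$,
\[ \tau-v\cdot\xi+R\psi_0(v)\ge R\vartheta(v)-\beta\sqrt{1+|v|^2}\ge-b_0, \]
with $b_0$ independent of $R$. Therefore
\[ \tilde f(t,x)=R^{-n/4}f(t,x/\sqrt R)\in\C(\psi),\qquad \psi(v)=R\psi_0(v/\sqrt R)+b_0, \]
and $\psi\in\Psi_n(\Lambda,V)$.

At the point of $\Sigma$ with normal $(-1,v_0)$, the nonnegative function $v\mapsto\tau-v\cdot\xi+\psi_0(v)$ vanishes at $v_0$. It is thus $O(|v-v_0|^2)$. So, at the frequency of $\tilde f$ corresponding to a point of $B\cap\U_\beta(R\Sigma)$, we have $p_v\lesssim1$ whenever $|v-\sqrt Rv_0|\le1/2$. It follows that
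\[ \|\widehat f\|^2_{L^2(B)}\lesssim\int_{|v|\le V}\|\tilde f_{1,v}\|^2\,dv. \]

Take $w(t,x)=A\log V\cdot\mathbf 1_E(t,x/\sqrt R)$. In the definition of $K_{1,v}w$, fix $Z_1,\dots,Z_n$. As $Z_0$ varies, the corresponding point in the original coordinates moves along a line with speed comparable to $1$. The $1$-GCC therefore gives $K_{1,v}w\ge c_0A\log V$ for $|v|\le V$, where $c_0=c_0(d,\ell,\gamma)>0$. Theorem \ref{key} with $\alpha=c_0A/2$ now yields
\[ V^{c_0A}\|\widehat f\|^2_{L^2(B)}\lesssim V^{c_0A/2}\bigl(V^A\|f\|^2_{L^2(E)}+\|f\|^2\bigr).\qedhere \]
\end{proof}

\begin{proof}[Proof of Theorems \ref{sphere} and \ref{convex}]
The PLS theorem covers any bounded range of $R$, so assume $R$ is large. Put $A=\min\{\eps,1\}$. Apply Proposition \ref{local} with $V=\sqrt R$ to $O(1)$ balls covering $\U_\beta(R\Sigma)$, and absorb the last term. This proves \eqref{main1}, and hence Theorem \ref{sphere}.

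For \eqref{main2} we localize as in \cite{GJM}. Fix $\varphi\in C_c^\infty(B(0,1))$ with $|\widehat\varphi|\ge1$ on some ball $B(0,c_1)$, and define $f^\zeta$ by $\widehat{f^\zeta}(\xi)=\widehat\varphi(\delta(\xi-\zeta))\widehat f(\xi)$. Plancherel's theorem in $\zeta$ gives
\[ \delta^d\int|f^\zeta(x)|^2\,d\zeta=C\delta^{-d}\int|\varphi(y/\delta)|^2|f(x-y)|^2\,dy. \]
Let $V=V_0+c_1/(c\delta\sqrt R)$, with $V_0$ a large constant. If $V>\sqrt R$, then \eqref{main2} follows from \eqref{main1}. Otherwise apply Proposition \ref{local} to $f^\zeta$ and $B(\zeta,c_1/\delta)$, and integrate against $\delta^dd\zeta$:
\[ \|f\|^2\lesssim V^A\|f\|^2_{L^2(\U_\delta(E))}+V^{-\eta}\|f\|^2. \]
The last term is absorbed when $V_0$ is large enough.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counter}]
For large $j$, put
\[ N=j^2,\qquad a=R_jj^{-3}(N+1)^{-d},\qquad b=4d(N+1)^{d-1}, \]
and define $z_1=ae_1$ and $z_i=a(N+1)^{i-1}e_1+be_i$ for $2\le i\le d$. Every unit vector $\omega$ satisfies $\max_i|z_i\cdot\omega|\ge1$, since otherwise all its coordinates would be smaller than $1/(2d)$ in modulus. Hence
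\[ E_j=\bigcup_{i=1}^d\{x:|\cos(z_i\cdot x/2)|\le1/2\} \]
satisfies the $1$-GCC with $\ell=4\pi$ and $\gamma=1/6$.

The trigonometric polynomial $P_j=\prod_{m=1}^d\bigl((1+e^{iz_m\cdot x})/2\bigr)^N$ is at most $2^{-N}$ in modulus on $E_j$. It has $(N+1)^d$ frequencies, whose first coordinates are distinct multiples of $a$ in $[0,R_jj^{-3})$, and its coefficients sum to $1$. Fix a nonzero Schwartz function $\varphi$ with spectrum in $B(0,1/2)$, and set $g_j=e^{iR_jx_1/j}\varphi P_j$. By orthogonality, $\|g_j\|\ge(N+1)^{-d/2}\|\varphi\|$. Therefore
\[ \|g_j\|_{L^2(E_j)}\le2^{-N}(N+1)^{d/2}\|g_j\|. \]

Consider the points $j^{-1}e_1+R_j^{-1}\xi$, where $\xi$ is a frequency of $P_j$. Their first coordinates lie in $[j^{-1},j^{-1}+j^{-3})$ and are separated by at least $j^{-O(1)}$. Their other coordinates are at most $2^{-j}j^{O(1)}$. Interpolate them by disjointly supported bump functions of the first coordinate. Each derivative of the $j$th group of bumps is $O(2^{-j}j^{O(1)})$. So all these points, for all large $j$, lie on the graph of a single $G\in C_c^\infty(\R;\R^{d-1})$.

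Take any compact smooth submanifold of codimension $k$ containing the segment $[0,1]e_1$. Let $\Sigma$ be its image under $(y_1,y')\mapsto(y_1,y'+G(y_1))$. Then $\spec g_j\subset\U_1(R_j\Sigma)$.

Finally, choose $r_j$ with $\|g_j\|_{L^2(|x|>r_j)}\le2^{-N}\|g_j\|$, and balls $B_j=B(x_j,r_j)$ at mutual distances greater than $4\pi$. Let $E$ be the complement of $\bigcup_j(B_j\setminus(x_j+E_j))$. A segment of length $4\pi$ meets at most one $B_j$, so $E$ satisfies the $1$-GCC. The functions $f_j=g_j(\cdot-x_j)$ have the required properties.
\end{proof}

\section{Decay rates for waves with measurable damping}

We prove Theorem \ref{decay} by the resolvent method of \cite{G,GJM}, keeping track of the loss in Theorem \ref{sphere}. We use the following result.

\begin{thm}[Borichev--Tomilov \cite{BT}]\label{BT}
Let $\mathcal A$ generate a bounded $C_0$-semigroup on a Hilbert space, with $i\R$ in its resolvent set. If $\nu>0$ and $\|(\mathcal A-i\lambda)^{-1}\|=O(|\lambda|^\nu)$ as $|\lambda|\to\infty$, then $\|e^{t\mathcal A}\mathcal A^{-1}\|=O(t^{-1/\nu})$ as $t\to\infty$.
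\end{thm}

\begin{proof}[Proof of Theorem \ref{decay}]
Let $J=(1-\Delta)^{s/4}$. Equation \eqref{wave} corresponds to the contraction semigroup on $H^{s/2}\times L^2$ generated by
\[ \mathcal A(u_1,u_2)=(u_2,-J^2u_1-au_2), \]
with domain $H^s\times H^{s/2}$. Since $a$ is bounded, $E=\{a\ge c\}$ satisfies the $1$-GCC for small $c>0$.

Let $(\mathcal A-i\lambda)U=F$, with $U=(u_1,u_2)$ and $\lambda\ge0$. Below, $\|U\|$ and $\|F\|$ are energy norms. The real part of $\langle F,U\rangle$ gives $\|a^{1/2}u_2\|^2\le\|F\|\|U\|$. Put
\[ z_\pm=u_2\pm iJu_1,\qquad M=\|F\|+(\|F\|\|U\|)^{1/2}. \]
The equation implies
\[ \|(J-\lambda)z_+\|+\|(J+\lambda)z_-\|+\|u_2\|_{L^2(E)}\lesssim M. \]
Hence $\|z_-\|\lesssim M$, and $\|z_+\|_{L^2(E)}\lesssim M$ because $z_+=2u_2-z_-$.

Define $R\ge0$ by $(1+R^2)^{s/4}=\max\{\lambda,1\}$, and let $\Pi$ be the Fourier projection onto $\{||\xi|-R|\le1\}$. Outside this annulus, the symbol of $J-\lambda$ has modulus $\gtrsim(1+R)^{s/2-1}$. Thus
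\[ \|z_+-\Pi z_+\|\lesssim\kappa M,\qquad \kappa=1+(1+R)^{1-s/2}. \]
Theorem \ref{sphere}, applied to $\Pi z_+$, gives $\|U\|\lesssim(1+R)^\eps\kappa M$. By Young's inequality,
\[ \|U\|\lesssim(1+R)^{2\eps}\kappa^2\|F\|\lesssim(1+|\lambda|)^\nu\|F\|, \]
provided $\eps$ is small enough. The case $\lambda<0$ follows by exchanging $z_+$ and $z_-$.

The spectrum of $\mathcal A$ lies in the closed left half-plane, and its boundary points are approximate eigenvalues. The last estimate therefore places $i\R$ in the resolvent set, and Theorem \ref{BT} completes the proof.
\end{proof}

\end{document}
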